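\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Con}[Thm]{Conjecture}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[Thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Di}{\mathbb D}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Optimal Regularity of Infinity-Harmonic Functions on Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

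\begin{abstract}
Infinity-harmonic functions in the Euclidean plane were recently shown to be $C^{1,1/3}$. On curved surfaces these functions arise as best Lipschitz maps, and Daskalopoulos and Uhlenbeck conjectured that their gradients are H\"older continuous there as well.

We prove this with the \emph{optimal exponent}: on every smooth Riemannian surface, infinity-harmonic functions are $C^{1,1/3}$, and at no point of any surface can the exponent be improved. We also determine the optimal exponent on \emph{all smooth Finsler surfaces}. It equals $\min\{1/3,\,1/(\lambda_4-1)\}$, where $\lambda_4$ is an eigenvalue of a Sturm--Liouville problem attached to the tangent norm, and it can be arbitrarily small. The estimates hold for $p$-harmonic functions, \emph{uniformly} in $2\le p\le\infty$.

The proof constructs, in the hodograph plane, a four-parameter family of saddle-shaped solutions, and compares a given solution with a member of this family at two points.
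\end{abstract}

\subsection*{Keywords}
Infinity Laplacian, $p$-harmonic function, best Lipschitz map, Finsler surface, hodograph transform, topological degree.

\tableofcontents

\section{Introduction}

\subsection{Nontechnical overview.}

Infinity-harmonic functions were introduced by Aronsson \cite{Ar67} as the functions whose Lipschitz constant cannot be lowered by any local modification. In Euclidean space they are the limits of $p$-harmonic functions as $p\to\infty$, and the viscosity solutions of $D^2u(Du,Du)=0$, see \cite{BDM,Je}. This equation controls a single second derivative, which makes regularity hard to obtain.

In the plane, Savin \cite{Sa} proved that solutions are $C^1$, and Evans and Savin \cite{ESa} that they are $C^{1,\alpha}$ for some $\alpha>0$. Aronsson's solution $|x|^{4/3}-|y|^{4/3}$ from \cite{Ar84} shows that $\alpha\le 1/3$. The endpoint $C^{1,1/3}$ was reached recently by Xu \cite{Xu}, and Sobral, Teixeira and Urbano \cite{STU} deduced a uniform estimate. In higher dimensions Evans and Smart \cite{ESm} proved differentiability, and a $C^{1,\alpha}$ estimate with a non-explicit exponent appears in \cite{OAI}.

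All of these results concern the flat metric. Curved metrics enter through the work of Daskalopoulos and Uhlenbeck \cite{DU}, who use infinity-harmonic maps from hyperbolic surfaces to the circle to study Thurston's best Lipschitz maps and their geodesic laminations. They had to work without differentiability, and they conjectured \cite[Conjecture 9.1]{DU} that the Euclidean theory, including the theorem of Evans and Savin, extends to general Riemannian metrics.

We prove the two-dimensional regularity statement of this conjecture, with the endpoint exponent $1/3$. As far as we know, even $C^1$-regularity had not been established on curved surfaces. We treat Finsler metrics at the same time, and here a new phenomenon occurs. The exponent is still $1/3$ where the gradient does not vanish, but at critical points it depends on the shape of the unit ball.

\subsection{The variational problem.}

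Let $M$ be a smooth surface with a \emph{Finsler metric} $F$. Thus $F(z,v)$ is smooth and positive for $v\neq0$, positively homogeneous of degree one in $v$, and the $v$-Hessian of $F^2$ is positive definite. We do not assume $F(z,-v)=F(z,v)$. The dual norm is
\[
H(z,\xi)=\max\{\xi(v):F(z,v)=1\},
\]
and we write $H(du)$ for $H(z,du(z))$. For a Riemannian metric, $H(du)=|du|$. Fix also a smooth positive area element $dm$ on $M$.

\begin{Def}\label{def:harmonic}
Let $\Omega\subset M$ be open. For $2\le p<\infty$, a function $u\in W^{1,p}_{loc}(\Omega)$ is \emph{$p$-harmonic} if it is a local minimizer of $\int H(du)^p\,dm$. A locally Lipschitz function $u$ is \emph{$\infty$-harmonic} if
\[
\esssup_G H(du)\le\esssup_G H(dv)
\]
whenever $G\Subset\Omega$ is open and $v\in C(\overline G)$ is locally Lipschitz in $G$ with $v=u$ on $\partial G$.
\end{Def}

H\"older norms on relatively compact sets are taken with respect to a fixed finite system of charts.

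\subsection{Results regarding Riemannian surfaces.}

\begin{Thm}\label{thm:riem}
Let $M$ be a smooth Riemannian surface and let $\Omega'\Subset\Omega\subset M$ be open. Every $\infty$-harmonic function in $\Omega$ belongs to $C^{1,1/3}_{loc}(\Omega)$. Moreover, there is a constant $C$ such that for all $2\le p\le\infty$ and all $p$-harmonic $u$ in $\Omega$,
\[
\|du\|_{C^{1/3}(\Omega')}\le C\osc_\Omega u,\qquad
\big\||du|^2\big\|_{C^{2/3}(\Omega')}\le C\big(\osc_\Omega u\big)^2 .
\]
\end{Thm}

In \cite{DU}, an $\infty$-harmonic map to the circle is by definition a uniform limit of $p$-harmonic maps along a sequence $p\to\infty$. Applying Theorem \ref{thm:riem} to local lifts gives the following.

\begin{Cor}
Every $\infty$-harmonic map from a closed Riemannian surface to the circle is $C^{1,1/3}$. The approximating $p$-harmonic maps converge to it in $C^{1,\gamma}$ for every $\gamma<1/3$.
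\end{Cor}

\subsection{Results regarding Finsler surfaces: a spectral formula for the exponent.}

In a chart put $f(z,\theta)=F(z,e^{i\theta})$. For fixed $z$ consider the eigenvalue problem
\begin{equation}\label{SL}
-(f^2\psi')'=\lambda\,f(f+f'')\,\psi\qquad\text{on }\T=\R/2\pi\mathbb Z,
\end{equation}
where primes denote $\theta$-derivatives. Its eigenvalues do not depend on the chart, are continuous in $z$, and satisfy
\begin{equation}\label{spec}
0=\lambda_0<\lambda_1=\lambda_2=1<\lambda_3(z)\le\lambda_4(z)<\lambda_5(z)\le\cdots,
\end{equation}
see Subsection \ref{sec:spectrum}. In convex geometry this is the spectrum of the Hilbert--Brunn--Minkowski operator of the body $\{H(z,\cdot)\le1\}$, cf.\ \cite{KM}. For a Riemannian metric, $\lambda_3=\lambda_4=4$. Hence Theorem \ref{thm:riem} is the case $\kappa=3$ of the next result.

\begin{Thm}\label{thm:finsler}
Let $\Omega'\Subset\Omega$ be open subsets of a Finsler surface. Suppose that $\kappa\ge3$ and $\lambda_4\le\kappa+1$ in $\Omega$. There is a constant $C$ such that for all $2\le p\le\infty$, every $p$-harmonic function $u$ in $\Omega$ is $C^1$ and has the following properties.

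\smallskip
a) $\|du\|_{C^{1/\kappa}(\Omega')}\le C\osc_\Omega u$.

\smallskip
b) $\|H(du)^{2\kappa/3}\|_{C^{2/3}(\Omega')}\le C(\osc_\Omega u)^{2\kappa/3}$.

\smallskip
c) On the set $\{du\ne0\}$ the function $u$ is locally $C^{1,1/3}$.
\end{Thm}

Neither of the two restrictions on $\kappa$ can be relaxed.

\begin{Thm}[Optimality]\label{thm:sharp}
Let $z_*$ be any point of a Finsler surface. In a neighbourhood of $z_*$ there is an $\infty$-harmonic function $U$ with the following properties.

\smallskip
a) $H(dU(z))$ is comparable to $|z-z_*|^{1/(\lambda_4(z_*)-1)}$.

\smallskip
b) Arbitrarily close to $z_*$ there are non-critical points at which $dU$ satisfies no H\"older condition of exponent larger than $1/3$.
\end{Thm}

Consequently, if $\Omega\Subset M$, then the largest $\gamma$ such that all $\infty$-harmonic functions on open subsets of $\Omega$ are locally $C^{1,\gamma}$ is exactly
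\[
\gamma=\inf_{z\in\Omega}\ \min\Big\{\frac13,\ \frac1{\lambda_4(z)-1}\Big\}.
\]
This number can be arbitrarily small, even for a symmetric norm on $\R^2$; see Example \ref{ex:square}.

\subsection{Plan of the paper.}

Section \ref{sec:methods} states the two-point estimate behind the theorems and describes the method. Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:hodo} we write the equation in the hodograph plane and invert its linearization, uniformly in $p$. The comparison solutions are constructed in Section \ref{sec:saddles} and used in Section \ref{sec:compare} to prove the two-point estimate. In Section \ref{sec:limit} we let $p\to\infty$ and complete the proofs. Section \ref{sec:conj} contains a conjecture on metrics of low regularity.

\section{Methods from Planar Analysis}\label{sec:methods}

\subsection{A two-point estimate.}

Work in a chart, and write $\Di(z,r)$ for Euclidean discs. If $du(z)\ne0$, let $e^{i\theta}$ be the direction of the vector that maximizes $du(z)$ on $\{F(z,\cdot)=1\}$, and set
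\[
\zeta_u(z)=H(du(z))\,e^{i\theta}.
\]
At critical points set $\zeta_u=0$. For the flat metric $\zeta_u$ is the gradient. Given $\kappa\ge3$, put $\Theta(0,0)=0$ and
\[
\Theta(\zeta,\zeta')=\Theta(\zeta',\zeta)=|\zeta|^\kappa\Big(|1-\zeta'/\zeta|^3+(1-|\zeta'/\zeta|)^{3/2}\Big),\qquad |\zeta'|\le|\zeta|,\quad\zeta\ne0 .
\]
This function is continuous and homogeneous of degree $\kappa$. For $|\zeta'|\le|\zeta|$ it satisfies
\begin{equation}\label{gauge}
|\zeta-\zeta'|^\kappa+|\zeta|^{\kappa-3}|\zeta-\zeta'|^3+\big(|\zeta|^{2\kappa/3}-|\zeta'|^{2\kappa/3}\big)^{3/2}\le C_\kappa\,\Theta(\zeta,\zeta').
\end{equation}

\begin{Thm}\label{thm:twopoint}
Suppose that $\kappa\ge3$ and $\lambda_4\le\kappa+1$ near $z_*$. There are a disc $\UU$ centred at $z_*$ and a constant $C$ with the following property. If $2\le p<\infty$ and $u$ is $p$-harmonic with $H(du)\le L$ in $\Di(z_0,2R)\subset\UU$, then
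\begin{equation}\label{twopoint}
\Theta\big(\zeta_u(z_1),\zeta_u(z_2)\big)\le C L^\kappa\,\frac{|z_1-z_2|}{R},\qquad z_1,z_2\in\Di(z_0,R).
\end{equation}
\end{Thm}

The idea is easiest to see for the flat metric and, formally, $p=\infty$. The translates, rotations and multiples of Aronsson's solution have injective gradients, with inverses
\[
Z(\zeta)=w+3c\,|\zeta|^2\bar\zeta+\bar c\,\zeta^3,\qquad w,c\in\C,\quad c\neq 0 .
\]
The four real parameters can be chosen so that this saddle has the same gradient as $u$ at both $z_1$ and $z_2$. If \eqref{twopoint} fails, then $c$ is small, and the saddle is steeper than $u$ on a curve surrounding the two points. The argument principle then allows only one point where the gradients agree, which is a contradiction.

On a curved surface there are no translations and no explicit saddles. The main work is to construct such a family with bounds that survive as $p\to\infty$, although the equation loses its ellipticity and the Jacobian of $Z$ degenerates along curves.

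\subsection{Relation to other work.}

The hodograph transform is a classical tool for these equations. Iwaniec and Manfredi \cite{IM} used it to find the optimal regularity of planar $p$-harmonic functions for fixed finite $p$. For $p=\infty$ it leads to the heat equation, as Aronsson observed. From this Brustad \cite{Br} derived $C^{1,1/3}$-regularity under an injectivity assumption on the gradient. In Xu's proof \cite{Xu}, which is based on inverse mean curvature flow, the same equation governs Euclidean support functions. For the degenerate Beltrami equations of dimer models, Astala, Duse, Prause and Zhong \cite{ADPZ} obtain the H\"older exponent $1/3$ from the third order behaviour of an injective hodograph map at its cusps. Proposition \ref{prop:geometry} below is an estimate of this kind. These works analyse the unknown solution, whereas we transform only the comparison functions.

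Estimating a solution by counting its tangencies with a model saddle is an idea from minimal surface theory; see the use of Scherk's surface by Finn and Osserman \cite{FO}. For translation invariant Hamiltonians in the plane, $C^1$-regularity is due to Wang and Yu \cite{WY}. For Hamiltonians $\langle A(x)\xi,\xi\rangle$ with variable coefficients, Siljander, Wang and Zhou \cite{SWZ} proved everywhere differentiability. Our proof does not use any earlier regularity theorem for $p=\infty$.

\section{Terminology and Preliminaries}\label{sec:prelim}

\subsection{Local frames.}

All questions are local. We identify a neighbourhood of $z_*$ with an open set in $\C$, and write $z=x+iy$ and $dm=m\,dx\,dy$. After patching $F^2$ and $m$ with their Euclidean counterparts away from $z_*$, we may assume that they are defined on $\C$ and are Euclidean outside a compact set. Constants $c,C$ may depend on $F,m,z_*,\kappa$, but \emph{never on $p$}. We write $a\simeq b$ for $ca\le b\le Ca$. In computing indices and winding numbers we identify $\xi_1dx+\xi_2dy$ with $\xi_1+i\xi_2$.

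Let $\eta_1=\cos\theta\,dx+\sin\theta\,dy$ and $\eta_2=-\sin\theta\,dx+\cos\theta\,dy$, and put
\begin{equation}\label{frame}
\omega_1=f\eta_1+f_\theta\eta_2,\qquad\omega_2=\eta_2/f,\qquad A=f(f+f_{\theta\theta}),\qquad B=f^{-2}.
\end{equation}
The convexity assumption on $F$ means that $A>0$. Direct computation gives
\begin{equation}\label{structure}
\partial_\theta\omega_1=A\omega_2,\qquad\partial_\theta\omega_2=-B\omega_1,\qquad\omega_1\wedge\omega_2=dx\wedge dy .
\end{equation}
The covector $\omega_1$ is the $v$-differential of $F$ at $e^{i\theta}$. Hence $H(z,\omega_1)=1$ and $H_\xi(z,\omega_1)=e^{i\theta}/f$, and
\begin{equation}\label{zeta}
\zeta_u(z)=e^{t+i\theta}\quad\Longleftrightarrow\quad du(z)=e^t\omega_1(z,\theta).
\end{equation}
The correspondence \eqref{zeta} and its inverse are homogeneous of degree one and smooth away from zero. Therefore
\begin{equation}\label{bilip}
|du(z_1)-du(z_2)|\le C\big(|\zeta_u(z_1)-\zeta_u(z_2)|+|\zeta_u(z_1)|\,|z_1-z_2|\big),
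\end{equation}
and the same holds with $du$ and $\zeta_u$ interchanged.

\subsection{The spectrum of a norm.}\label{sec:spectrum}

Problem \eqref{SL} reads $\Lambda_z\psi=\lambda\psi$, where $\Lambda_z\psi=-A^{-1}(B^{-1}\psi')'$. The measures $B\,d\theta$ and $A\,d\theta$ are twice the areas swept out by the unit vector $e^{i\theta}/f$ and by the unit covector $\omega_1$. A linear change of coordinates multiplies them by reciprocal constants. Thus the spectrum does not depend on the chart, and for a Riemannian metric it is $0,1,1,4,4,\dots$.

By the oscillation theorem for periodic problems \cite[Chapter 8, Theorem 3.1]{CL}, we have $\lambda_{2n}<\lambda_{2n+1}$, and eigenfunctions for $\lambda_{2n-1}$ and $\lambda_{2n}$ have exactly $2n$ zeros in $\T$. The functions $\cos\theta/f$ and $\sin\theta/f$ are eigenfunctions with eigenvalue $1$ and have two zeros. This gives \eqref{spec}.

Let $\psi_0,\psi_1,\dots$ be eigenfunctions, orthonormal in $L^2(A\,d\theta)$. Put $E_z=\operatorname{span}\{\psi_3,\psi_4\}$, and let $|\psi|$ denote the $L^2(A\,d\theta)$-norm on this plane. Since $\lambda_2<\lambda_3$ and $\lambda_4<\lambda_5$, the plane $E_z\subset C^\infty(\T)$ and the restriction of $\Lambda_z$ to it depend continuously on $z$.

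\begin{Lem}\label{lem:sturm}
Every nonzero $\psi\in E_z$ has exactly four zeros, and they are simple.
\end{Lem}

\begin{proof}
We recall the classical argument of Sturm and Liouville. The claim holds for eigenfunctions, so let $\psi=c_3\psi_3+c_4\psi_4$ with $c_3c_4\ne0$ and $\lambda_3<\lambda_4$. By Rolle's theorem on the circle, $\Lambda_z$ does not decrease the number of zeros, counted either with or without multiplicity. Since $\lambda_4^{-n}\Lambda_z^n\psi\to c_4\psi_4$ in $C^1$, the function $\psi$ has at most four zeros with multiplicity. Since $\lambda_3^n\Lambda_z^{-n}\psi\to c_3\psi_3$, it has at least four distinct zeros.
\end{proof}

\begin{ex}\label{ex:square}
Let $f_n$ be the convolutions of $|\cos\theta|+|\sin\theta|$ with a smooth, strictly positive approximate identity on $\T$. They define symmetric norms satisfying our assumptions, with $1\le f_n\le\sqrt2$. The measures $A_n\,d\theta$ converge to a measure carried by $\frac\pi2\mathbb Z$. If $\psi$ vanishes at these four points, then $\psi(\theta)^2\le\operatorname{dist}(\theta,\frac\pi2\mathbb Z)\int(\psi')^2$. Hence
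\[
\int A_n\psi^2\le o(1)\int f_n^2(\psi')^2
\]
on a subspace of codimension four. By the max-min principle, $\lambda_4\to\infty$ as $n\to\infty$.
\end{ex}

\subsection{$p$-harmonic functions.}

For finite $p$, the $p$-harmonic functions are the weak solutions of
\begin{equation}\label{EL}
\operatorname{div}\mathcal A(z,du)=0,\qquad\mathcal A=mH^{p-1}H_\xi .
\end{equation}
They are $C^1$ by \cite{To}, and hence smooth where $du\ne0$. We use these facts only qualitatively.

\begin{Lem}\label{lem:index}
Let $u,U$ be $p$-harmonic near $z_1$, with $p<\infty$ and $du(z_1)=dU(z_1)\ne0$. Then either $dU-du$ vanishes near $z_1$, or it has an isolated zero of negative index at $z_1$.
\end{Lem}

\begin{proof}
Near $z_1$ the difference $v=U-u$ solves $\operatorname{div}(a\,dv)=0$, where the matrix $a=\int_0^1\mathcal A_\xi(z,du+s\,dv)\,ds$ is smooth and positive definite. By the theorem of Hartman and Wintner \cite{HW}, either $v$ is constant near $z_1$, or in suitable linear coordinates
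\[
\partial_zv=b(z-z_1)^n+o(|z-z_1|^n),\qquad b\ne0 .
\]
Here $n\ge1$ because $dv(z_1)=0$, and the index of $dv$ is $-n$.
\end{proof}

\section{The Hodograph System}\label{sec:hodo}

Put $\eps=1/(p-1)\in(0,1]$. If $du=e^t\omega_1$, then the contraction of $dx\wedge dy$ with $\mathcal A(z,du)$ is $e^{t/\eps}m\,\omega_2$. So a $p$-harmonic function corresponds to a surface in $(z,t,\theta)$-space on which the two forms
\begin{equation}\label{forms}
e^t\omega_1,\qquad e^{t/\eps}m\,\omega_2
\end{equation}
are closed. Define smooth functions $\alpha,\beta$ of $(z,\theta)$ by $d_z\omega_1=\alpha\,dx\wedge dy$ and $d_z(m\omega_2)=m\beta\,dx\wedge dy$. By \eqref{structure}, the differentials of the forms \eqref{forms} are positive multiples of
\[
dt\wedge\omega_1+A\,d\theta\wedge\omega_2+\alpha\,dx\wedge dy,\qquad
dt\wedge\omega_2-\eps B\,d\theta\wedge\omega_1+\eps\beta\,dx\wedge dy .
\]
Thus both forms are closed on a graph $z=Z(t,\theta)$ if and only if
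\begin{equation}\label{system}
\begin{cases}
\ \omega_1(Z_\theta)-A\,\omega_2(Z_t)+\alpha J=0,\\
\ \omega_2(Z_\theta)+\eps B\,\omega_1(Z_t)+\eps\beta J=0,
\end{cases}
\qquad J=\det(Z_t,Z_\theta),
\end{equation}
where all coefficients are evaluated at $(Z,\theta)$.

To treat small $\eps$ we write $Z=w+Y$, with $w\in\C$ constant, and weight the derivatives as follows:
\[
\DD Y=(\DD_1,\DD_2,\DD_3,\DD_4)=\Big(\eta_1(Y_\theta),\ \eta_2(Y_t),\ \sqrt\eps\,\eta_1(Y_t),\ \eta_2(Y_\theta)/\sqrt\eps\Big).
\]
The weights cancel in the Jacobian, $J=\DD_3\DD_4-\DD_1\DD_2$. After dividing its second equation by $\sqrt\eps$, the system \eqref{system} becomes
\begin{equation}\label{weighted}
\begin{cases}
\ f\DD_1+\sqrt\eps f_\theta\DD_4-(A/f)\DD_2+\alpha J=0,\\
\ \DD_4/f+B(f\DD_3+\sqrt\eps f_\theta\DD_2)+\sqrt\eps\,\beta J=0,
\end{cases}
\end{equation}
which contains no negative power of $\eps$. Let $\LL_wY$ be the part of \eqref{weighted} that is linear in $\DD Y$, with coefficients frozen at $z=w$. Then \eqref{system} takes the form
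\begin{equation}\label{abstract}
\LL_wY=N_w(Y),\qquad N_w(Y)=\Phi(w,\theta,\sqrt\eps,Y,\DD Y),
\end{equation}
where $\Phi$ is smooth and vanishes to second order at $(Y,\DD Y)=0$.

In the rest of this section $\omega_1,\omega_2,A,B,\lambda_j,\psi_j$ are all taken at the point $w$. With $a=\omega_1(Y)$ and $b=\omega_2(Y)$, the identities \eqref{structure} give
\begin{equation}\label{linear}
\LL_wY=\Big(a_\theta-A(b+b_t),\ \ \eps^{-1/2}\big(b_\theta+B(a+\eps a_t)\big)\Big).
\end{equation}

\subsection{The model solutions.}

For $0\le\eps\le1$ and $j=3,4$, let $k_j=k_j(w,\eps)$ be the positive root of
\begin{equation}\label{roots}
(1+k)(1+\eps k)=\lambda_j(w).
\end{equation}
Then $0<k_3\le k_4\le\lambda_4(w)-1$. Let $K$ be the operator on $E_w$ with $K\psi_j=k_j\psi_j$. For $\psi\in E_w$ define $X=X_\psi:\R\times\T\to\C$ by
\begin{equation}\label{model}
\omega_2(X)=e^{tK}\psi,\qquad\omega_1(X)=-B^{-1}\partial_\theta\big((1+\eps K)^{-1}e^{tK}\psi\big),
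\end{equation}
and put
\[
\rho(t)=|e^{tK}\psi| .
\]
By \eqref{linear} and \eqref{roots}, $\LL_wX=0$ when $\eps>0$. The map $X$ is linear in $\psi$ and continuous in $(w,\eps,\psi)$. Moreover $\partial_tX_\psi=X_{K\psi}$, and a translation in $t$ replaces $\psi$ by $e^{tK}\psi$.

\begin{Lem}\label{lem:model}
Let $\psi\ne0$. Each curve $X(t,\cdot)$ has winding number $-1$ about the origin. Uniformly for $w$ in a compact set and $0\le\eps\le1$,
\[
|X|\simeq\rho,\qquad|X_t|\simeq\rho,\qquad|\omega_2(X_t)|+|\partial_\theta(\omega_2(X_t))|\simeq\rho .
\]
\end{Lem}

\begin{proof}
By \eqref{frame}, $X=e^{i\theta}(a/f-f_\theta b+ifb)$ with $a=\omega_1(X)$ and $b=\omega_2(X)$. Suppose first that $\eps=0$ or that $\psi$ is an eigenfunction. Then $a$ is a negative function times $b_\theta$. By Lemma \ref{lem:sturm}, the curve $e^{-i\theta}X$ avoids the origin and crosses the real axis four times, always clockwise. So $X$ has winding number $-2+1=-1$.

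In the remaining case, $\LL_wX=0$ gives
\[
-\det(X_t,X_\theta)=A\,\omega_2(X_t)^2+\eps B\,\omega_1(X_t)^2\ge c\,\eps\,(|X_t|^2+|X_\theta|^2).
\]
Hence $\overline X$ is a nonconstant quasiregular map. By the Stoilow factorization \cite[Section 5.5]{AIM}, the zeros of $X$ are isolated and have negative index. As $t\to\pm\infty$, the curve $X(t,\cdot)/\rho(t)$ converges uniformly to a curve given by an eigenfunction. The winding number is therefore $-1$ at both ends of the cylinder, and $X$ has no zeros.

We have shown that $X_\psi$ never vanishes, and this applies also to $X_t=X_{K\psi}$. The function $\omega_2(X_t)=Ke^{tK}\psi$ lies in $E_w$, so its zeros are simple. After translating to $t=0$ and normalizing $|\psi|=1$, the three estimates follow by compactness.
\end{proof}

\subsection{A linear estimate uniform in $p$.}

For functions on $\R\times\T$ put $\|h\|_\mu=\|e^{-\mu t}h\|_{W^{5,2}}$.

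\begin{Lem}\label{lem:linear}
Let $0\le\eps_*\le1$ and $\mu>0$, and suppose that $(1+\mu)(1+\eps_*\mu)$ is not an eigenvalue of $\Lambda_{z_*}$. For $(w,\eps)$ near $(z_*,\eps_*)$ with $0<\eps\le 1$, the operator
\[
\LL_w:e^{\mu t}W^{6,2}(\R\times\T)\to e^{\mu t}W^{5,2}(\R\times\T)
\]
is an isomorphism, and with $C$ independent of $w$ and $\eps$,
\[
\|Y\|_\mu+\|\DD Y\|_\mu\le C\,\|\LL_wY\|_\mu .
\]
\end{Lem}

\begin{proof}
Put $\nu_j=\sqrt{\lambda_j}$. Let $\phi_j=-\psi_j'/(\nu_jB)$ for $j\ge1$, and let $\phi_0$ be a normalized constant. The $\phi_j$ are orthonormal in $L^2(B\,d\theta)$. They are complete, since a function orthogonal to all $\phi_j$ with $j\ge1$ has zero derivative. For all $j\ge0$,
\[
A^{-1}\phi_j'=\nu_j\psi_j,\qquad-B^{-1}\psi_j'=\nu_j\phi_j .
\]
Apply these two first order operators alternately. It follows that in either basis the squared $W^{n,2}(\T)$-norm of a function with coefficients $c_j$ is comparable to $\sum(1+\nu_j^2)^n|c_j|^2$, locally uniformly in $w$.

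To solve $\LL_wY=(h_1,h_2)$, expand
\[
a=\sum a_j\phi_j,\qquad b=\sum b_j\psi_j,\qquad h_1=A\sum g_j\psi_j,\qquad h_2=B\sum l_j\phi_j .
\]
Multiply by $e^{-\mu t}$ and take the Fourier transform in $t$, so that $\partial_t$ becomes $s=\mu+i\tau$. Dropping the index $j$, we obtain from \eqref{linear}
\[
\nu a-(1+s)b=g,\qquad(1+\eps s)a-\nu b=\sqrt\eps\,l .
\]
With $\Delta=\nu^2-(1+s)(1+\eps s)$ the solution is
\[
a=\frac{\nu g-\sqrt\eps(1+s)l}{\Delta},\qquad b=\frac{(1+\eps s)g-\sqrt\eps\,\nu l}{\Delta}.
\]
Here
\[
\operatorname{Re}\Delta=\nu^2+\eps\tau^2-(1+\mu)(1+\eps\mu),\qquad\operatorname{Im}\Delta=-\tau(1+\eps+2\eps\mu).
\]
Thus $|\tau|\le|\Delta|$ and $\nu^2+\eps\tau^2\le|\Delta|+C$. For small $|\tau|$ the assumption on $\mu$ gives $|\operatorname{Re}\Delta|\ge c$. Altogether,
\[
|\Delta|\ge c\,(1+\nu^2+|\tau|+\eps\tau^2).
\]
Using $2\sqrt\eps\,\nu|s|\le\nu^2+\eps|s|^2$, we conclude that
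\[
(1+\sqrt\eps\,|s|)|a|+(1+|s|)|b|\le C(|g|+|l|).
\]
Square this inequality, multiply by $(1+\nu^2+\tau^2)^5$, sum in $j$ and integrate in $\tau$. This bounds the $\|\cdot\|_\mu$-norms of the functions $a$, $b$, $\sqrt\eps\,a_t$ and $b_t$ by $C\|h\|_\mu$. The components of $\DD Y$ are then bounded, in turn, by means of
\begin{align*}
\DD_2&=fb_t,& f\DD_3&=\sqrt\eps\,a_t-\sqrt\eps f_\theta\DD_2,\\
\DD_4&=f(h_2-B\sqrt\eps\,a_t),& f\DD_1&=h_1+Ab_t-\sqrt\eps f_\theta\DD_4 .
\end{align*}
As $\eps>0$, it follows that $Y\in e^{\mu t}W^{6,2}$. The solution is unique because $\Delta\ne0$.
\end{proof}

\section{Saddles on a Curved Surface}\label{sec:saddles}

In this section and the next, $\eps_*\in[0,1]$ is fixed. We work on the half-cylinder $t\le0$, which we identify with the punctured closed unit disc through $\zeta=e^{t+i\theta}$. For $t\le0$ let
\[
\Sigma_t=(t-1,t)\times\T,\qquad[Y]_t=\|(Y,\DD Y)\|_{W^{5,2}(\Sigma_t)} .
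\]
The space $W^{5,2}(\Sigma_t)$ is an algebra, is stable under composition with smooth functions, and embeds compactly in $C^3(\overline{\Sigma}_t)$. Since $\Phi$ in \eqref{abstract} vanishes to second order,
\begin{equation}\label{quadratic}
\|N_w(Y)-N_w(\tilde Y)\|_{W^{5,2}(\Sigma_t)}\le C\big([Y]_t+[\tilde Y]_t\big)[Y-\tilde Y]_t\qquad\text{if }[Y]_t,[\tilde Y]_t\le1 .
\end{equation}
The model solutions satisfy $[X]_t\le C\rho(t)$ uniformly in $\eps$, because $\omega_2(X_\theta)=-\eps B\,\omega_1(X_t)$.

\subsection{Existence.}

\begin{Prop}\label{prop:exist}
There are an open disc $\VV$ centred at $z_*$, a neighbourhood $I$ of $\eps_*$ in $[0,1]$, and constants $\delta,C>0$ with the following property. For $\eps\in I\setminus\{0\}$, $w\in\VV$ and $\psi\in E_w$ with $|\psi|\le\delta$, the system \eqref{system} has a solution $Z=w+Y_{w,\psi}$ on $t\le0$ such that
\begin{equation}\label{close}
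[Y_{w,\psi}-X_\psi]_t\le C|\psi|\,\rho(t),\qquad t\le0 .
\end{equation}
For fixed $\eps$, the map $Y_{w,\psi}$ depends continuously on $(w,\psi)$ in the uniform norm.
\end{Prop}

\begin{proof}
Put $k_j^*=k_j(z_*,\eps_*)$. Choose $0<\sigma\le k_3^*/5$ so that both numbers $\mu_j=k_j^*+2\sigma$, $j=3,4$, satisfy the assumption of Lemma \ref{lem:linear}. Choose $\VV$ and $I$ so small that the lemma applies and $|k_j-k_j^*|\le\sigma$. If $\lambda_3(z_*)<\lambda_4(z_*)$, require also that $\lambda_3<\lambda_4$ on $\VV$.

For $h$ on the half-cylinder, define $T_jh$ by extending $h$ with a fixed bounded extension operator for $e^{\mu_jt}W^{5,2}$, applying $\LL_w^{-1}$, and restricting to $t\le0$. Then $\LL_wT_jh=h$, and
\begin{equation}\label{rightinv}
\|h\|_{W^{5,2}(\Sigma_t)}\le e^{(\mu_j+\sigma)t}\ \text{ for all }t\le0\quad\Longrightarrow\quad[T_jh]_t\le Ce^{\mu_jt}\ \text{ for all }t\le0 .
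\end{equation}

\noindent $1^\circ$. We first show how to add one mode to a known solution. Let $Y^0$ solve \eqref{abstract} with $[Y^0]_t\le C|\psi|e^{(k_3^*-\sigma)t}$. Let $\varphi\in E_w$, $|\varphi|\le|\psi|$, be a combination of eigenvectors of $K$ whose eigenvalues lie within $\sigma$ of $k_j^*$. Then
\[
|\varphi|e^{\mu_jt}\le|e^{tK}\varphi|\le|\varphi|e^{(k_j^*-\sigma)t},\qquad t\le0 .
\]
On the closed ball of radius $|\varphi|$ for the norm $\sup_{t\le0}e^{-\mu_jt}[V]_t$, consider the map
\begin{equation}\label{fixed}
V\longmapsto T_j\big(N_w(Y^0+X_\varphi+V)-N_w(Y^0)\big).
\end{equation}
By \eqref{quadratic} and $k_3^*\ge5\sigma$, the norm on $\Sigma_t$ of the argument of $T_j$ is at most
\[
C|\psi||\varphi|\,e^{(k_3^*+k_j^*-2\sigma)t}\le C|\psi||\varphi|\,e^{(\mu_j+\sigma)t}.
\]
The arguments for $V$ and $\tilde V$ differ by at most $C|\psi|e^{\sigma t}[V-\tilde V]_t$. By \eqref{rightinv}, for small $\delta$ the map \eqref{fixed} is a contraction of the ball. If $V$ is its fixed point, then $Y^0+X_\varphi+V$ solves \eqref{abstract}, and
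\[
[V]_t\le C|\psi||\varphi|e^{\mu_jt}\le C|\psi|\,|e^{tK}\varphi| .
\]

\noindent $2^\circ$. If $\lambda_3(z_*)=\lambda_4(z_*)$, apply step $1^\circ$ once, with $Y^0=0$, $\varphi=\psi$ and $j=4$. Otherwise write $\psi=c_3\psi_3+c_4\psi_4$; both summands depend continuously on $(w,\psi)$. Apply step $1^\circ$ first with $Y^0=0$, $\varphi=c_4\psi_4$ and $j=4$. Then apply it to the resulting solution with $\varphi=c_3\psi_3$ and $j=3$. In each application $|e^{tK}\varphi|\le\rho(t)$, so \eqref{close} follows.

\smallskip
\noindent $3^\circ$. Fix $\eps$ and let $(w_n,\psi^n)\to(w,\psi)$. We treat the applications of step $1^\circ$ in order, so we may assume that the corresponding maps $Y^0$ converge in $C^1$ on each strip. Any subsequence of the fixed points $V_n$ has a further subsequence that converges in $C^1$ on each strip, to some $V$ in the limiting ball. Along it, the arguments of $T_j$ in \eqref{fixed} converge pointwise and are bounded in $e^{\mu_jt}W^{5,2}$, so they converge weakly. The operator $\LL_w$, and hence $T_j$, is norm continuous in $w$. Therefore $V$ is the unique fixed point for $(w,\psi)$, and the whole sequence converges. The convergence is uniform on $t\le0$ because of the uniform exponential decay.
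\end{proof}

\subsection{Injectivity and the cubic lower bound.}

Setting $Y(0)=0$ makes $Y=Y_{w,\psi}$ continuous on $|\zeta|\le1$. Let $\kappa$ be as in Theorem \ref{thm:twopoint}, and shrink $\VV$ so that $\lambda_4\le\kappa+1$ on $\VV$.

\begin{Prop}\label{prop:geometry}
After decreasing $\delta$, there are constants $c_1,C_1>0$ and $0<r_0<1$ such that the following holds for $\eps\in I\setminus\{0\}$, $w\in\VV$ and $0<|\psi|\le\delta$.

\smallskip
a) $|Y|\le C_1|\psi|$. For $\zeta\ne0$ we have $|Y|\simeq\rho$ and $|Y-X|<|X|$.

\smallskip
b) Near $\{|\zeta|\le r_0\}$ the map $Z=w+Y$ is an orientation reversing homeomorphism onto its image, and $Z^{-1}=\zeta_U$ for a $p$-harmonic function $U$.

\smallskip
c) $|Z(\zeta)-Z(\zeta')|\ge c_1|\psi|\,\Theta(\zeta,\zeta')$ whenever $|\zeta|,|\zeta'|\le r_0$.
\end{Prop}

\begin{proof}
$1^\circ$. By \eqref{close}, the derivatives of $Y-X$ in $(t,\theta)$ of order at most three are $O(\delta\rho)$. For small $\delta$, Lemma \ref{lem:model} gives a). It also shows that $Y(t,\cdot)$ has winding number $-1$ and that $|Z_t|\simeq\rho$.

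Put $P=\omega_1(Z_t)$ and $S=\omega_2(Z_t)$, with the forms now evaluated at $(Z,\theta)$. The function $S$ differs from its model $Ke^{tK}\psi$ by $O(\delta\rho)$ in $C^2$. Hence
\begin{equation}\label{nondeg}
P^2+S^2\simeq\rho^2,\qquad|S|+|S_\theta|\simeq\rho .
\end{equation}
Inserting \eqref{system} into $J=P\,\omega_2(Z_\theta)-S\,\omega_1(Z_\theta)$ gives the identity
\[
(1-\alpha S+\eps\beta P)\,J=-(AS^2+\eps BP^2).
\]
The first factor is $1+O(\delta)$. Together with \eqref{nondeg} and \eqref{system}, this shows that
\begin{equation}\label{jacobian}
-J\simeq S^2+\eps\rho^2,\qquad|Z_\theta|\le C(|S|+\eps\rho).
\end{equation}
In particular $J<0$. Note that this sign comes from the equation; closeness to $X$ alone would not give it.

\smallskip
\noindent $2^\circ$. Since $\rho(t)\le|\psi|e^{k_3t}$, there is a constant $r_1<1$ such that on $|\zeta|\le r_1$ we have $|Y|<\min_{|\zeta|=1}|Y|$. The map $Y$ of the unit disc has degree $-1$ over each value taken on this smaller disc. As $J<0$, each such nonzero value has exactly one preimage, and the value $0$ is taken only at $\zeta=0$. Thus $Z$ is injective on $|\zeta|\le r_1$. Put $r_0=r_1/e$.

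Pull back the forms \eqref{forms} to the Jordan domain $Z(\{|\zeta|<r_1\})$, with $e^{t+i\theta}=Z^{-1}(z)$. By \eqref{system} they are closed away from $w$. They tend to zero at $w$, so they are closed as distributions in the whole domain. The first form is therefore $dU$ for some $U\in C^1$ with $\zeta_U=Z^{-1}$. The closedness of the second is equation \eqref{EL} for $U$. This proves b).

\smallskip
\noindent $3^\circ$. Fix $q=(t,\theta)$ with $e^t\le r_0$. In this step we divide $Y$ and $S$ by the constant $\rho(t)$, and $J$ by $\rho(t)^2$, without changing notation. Within distance $1$ of $q$, the map $Y$ is then uniformly bounded in $C^3$, and $S$ in $C^2$.

Rotate the target so that $Y=(y_1,y_2)$ with $\partial_ty_1(q)\ge c$. By the inverse function theorem, $(y_1,\theta)$ are coordinates, with uniform bounds, on a neighbourhood $Q$ of $q$ that corresponds to a square of fixed size centred at $q$. Let $\partial$ denote the derivative in $\theta$ at fixed $y_1$. Then $\partial y_2=J/\partial_ty_1$ and $\partial t=-\partial_\theta y_1/\partial_ty_1$, so \eqref{jacobian} gives
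\begin{equation}\label{vertical}
-\partial y_2\simeq S^2+\eps,\qquad|\partial t|\le C(|S|+\eps)\qquad\text{on }Q .
\end{equation}
Since $\partial S=S_\theta+S_t\,\partial t$, it follows from \eqref{nondeg} that $|S|+|\partial S|+\eps\ge c$ at $q$. After shrinking $Q$ by a fixed factor, one of these three terms is at least $c/6$ on all of $Q$. In each of the three cases, every segment $\Gamma\subset Q$ of length $\ell$ on which $y_1$ is constant satisfies
\[
\int_\Gamma(S^2+\eps)\,d\theta\ge c\,\ell^3 .
\]
By the Cauchy--Schwarz inequality we then have also
\[
\int_\Gamma(|S|+\eps)\,d\theta\le C\ell^{1/2}\Big(\int_\Gamma(S^2+\eps)\,d\theta\Big)^{1/2}\le C\Big(\int_\Gamma(S^2+\eps)\,d\theta\Big)^{2/3}.
\]

Let $q'=(t',\theta')\in\overline Q$ and $D=|Y(q)-Y(q')|\le C$. Join $q$ to $q'$ by such a segment $\Gamma$, followed by a segment on which $\theta$ is constant. The second segment has length at most $D$, so $t$ and $y_2$ change along it by at most $CD$. Hence $y_2$ changes along $\Gamma$ by at most $CD$, and \eqref{vertical} gives $\int_\Gamma(S^2+\eps)\,d\theta\le CD$. The two preceding inequalities and \eqref{vertical} now yield
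\begin{equation}\label{local}
|\theta-\theta'|^3+|t-t'|^{3/2}\le C\,|Y(q)-Y(q')|,\qquad q'\in\overline Q .
\end{equation}
In particular $|Y-Y(q)|\ge c$ on $\partial Q$. Since $Y$ is open, $Y(Q)$ contains the disc of radius $c$ about $Y(q)$. By injectivity, $|Y-Y(q)|\ge c$ on $\{|\zeta|\le r_1\}\setminus Q$.

\smallskip
\noindent $4^\circ$. Undoing the normalization, we have shown for $|\zeta'|\le|\zeta|\le r_0$, $\zeta\ne0$, that
\[
|Z(\zeta)-Z(\zeta')|\ge c\,\rho(t)\min\big\{1,\ |\theta-\theta'|^3+|t-t'|^{3/2}\big\}.
\]
Here $|\theta-\theta'|$ is the distance in $\T$, and $t'=-\infty$ if $\zeta'=0$. Claim c) follows, because $\rho(t)\ge|\psi||\zeta|^{k_4}\ge|\psi||\zeta|^\kappa$ and
\[
|1-\zeta'/\zeta|\le\min\{2,\,|t-t'|+|\theta-\theta'|\},\qquad 1-|\zeta'/\zeta|\le\min\{1,\,|t-t'|\}.\qedhere
\]
\end{proof}

\section{Comparison at Two Points}\label{sec:compare}

In the next two lemmas $\eps\in I\setminus\{0\}$ is fixed and $Z_{w,\psi}=w+Y_{w,\psi}$.

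\subsection{A steep saddle has at most one tangency.}

\begin{Lem}\label{lem:one}
Let $Z=Z_{w,\psi}$ with $w\in\VV$ and $0<|\psi|\le\delta$. Suppose that $u$ is $p$-harmonic with $H(du)<r_0$ in a neighbourhood of $Z(\{|\zeta|\le r_0\})$. Then the equation $\zeta_u(Z(\zeta))=\zeta$ has at most one solution with $0<|\zeta|<r_0$.
\end{Lem}

\begin{proof}
Let $U$ be given by Proposition \ref{prop:geometry}. The solutions are the zeros of the continuous map
\[
\Xi(\zeta)=(dU-du)(Z(\zeta))=|\zeta|\,\omega_1(Z(\zeta),\arg\zeta)-du(Z(\zeta)).
\]
On $|\zeta|=r_0$ we have $H(s\,du)<r_0=H(dU)$ for $0\le s\le1$, so $\Xi$ has the same winding number there as $\omega_1$. This number is $1$, since $\omega_1(e^{i\theta})=f>0$.

Consider the set of points of the punctured disc near which $\Xi$ vanishes identically. It is open, and by Lemma \ref{lem:index} it is relatively closed. It is therefore empty, as $\Xi\ne0$ on $|\zeta|=r_0$. Since $Z$ reverses orientation, Lemma \ref{lem:index} shows that every zero of $\Xi$ other than the origin is isolated and has positive index.

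If $du(w)\ne0$, then $\Xi(0)\ne0$, and $\Xi$ has exactly one zero. If $du$ vanishes near $w$, then the origin is an isolated zero of index $1$, and there is no other zero.

In the remaining case there are points $w_n\to w$ with $du(w_n)\ne0$. Choose $\psi^n\in E_{w_n}$ with $|\psi^n|=|\psi|$ and $\psi^n\to\psi$. For large $n$ the maps $Z_{w_n,\psi^n}$ satisfy the assumptions of the lemma, and the corresponding maps $\Xi_n$ converge uniformly to $\Xi$. Two isolated zeros of $\Xi$ with positive index would give two zeros of $\Xi_n$, contrary to the first case.
\end{proof}

\subsection{Prescribing two tangencies.}

\begin{Lem}\label{lem:two}
Let $0<s\le\delta$ and $\overline{\Di}(z_1,2C_1s)\subset\VV$. Suppose that $0<|\zeta_1|,|\zeta_2|<r_0$ and
\[
0<|z_1-z_2|<c_1s\,\Theta(\zeta_1,\zeta_2).
\]
Then there are $w\in\Di(z_1,2C_1s)$ and $\psi\in E_w$ with $0<|\psi|\le s$ such that $Z_{w,\psi}(\zeta_1)=z_1$ and $Z_{w,\psi}(\zeta_2)=z_2$.
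\end{Lem}

\begin{proof}
The planes $E_w$ form a vector bundle over the disc $\VV$, so we may identify them continuously and isometrically with $\R^2$. For $0\le\tau\le1$ put $w_\tau=z_1+\tau(w-z_1)$. On the bidisc $\{|w-z_1|\le2C_1s\}\times\{|\psi|\le s\}$ define
\[
\Psi_\tau(w,\psi)=\Big(w-z_1+\tau Y_{w,\psi}(\zeta_1),\ \ Y_{w_\tau,\psi}(\zeta_1)-Y_{w_\tau,\psi}(\zeta_2)-\tau(z_1-z_2)\Big).
\]
This homotopy is continuous by Proposition \ref{prop:exist}. By parts a) and c) of Proposition \ref{prop:geometry}, the first component is nonzero when $|w-z_1|=2C_1s$, and the second is nonzero when $|\psi|=s$. So $\Psi_1$ and $\Psi_0$ have the same Brouwer degree over the origin.

The map $\Psi_0$ is a product, and its degree is the winding number of
\[
\psi\longmapsto Y_{z_1,\psi}(\zeta_1)-Y_{z_1,\psi}(\zeta_2),\qquad|\psi|=s .
\]
Move $\zeta_2$ to the origin along a path in $\{|\zeta|<r_0\}$ that avoids $\zeta_1$. By injectivity the loop does not pass through zero, and it becomes $\psi\mapsto Y_{z_1,\psi}(\zeta_1)$. Since $|Y-X|<|X|$, this has the same winding number as $\psi\mapsto X_\psi(\zeta_1)$. The latter map is a linear isomorphism, by Lemma \ref{lem:model}.

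Hence the degree is $\pm1$ and $\Psi_1$ has a zero $(w,\psi)$. At this zero $Z_{w,\psi}(\zeta_i)=z_i$ for $i=1,2$, and $\psi\ne0$ because $z_1\ne z_2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:twopoint}.}

Finitely many of the neighbourhoods $I$ cover $[0,1]$, so it suffices to consider $\eps$ in one of them. Let $\UU\subset\VV$ be a disc centred at $z_*$ of radius at most $C_1\delta$. Multiplying $u$ by a positive constant, we may assume that $L=r_0/2$. Put $s=R/(4C_1)\le\delta$ and $\zeta_i=\zeta_u(z_i)$. We claim that
\begin{equation}\label{claim}
c_1s\,\Theta(\zeta_1,\zeta_2)\le|z_1-z_2|,
\end{equation}
which is \eqref{twopoint}.

Suppose that $\zeta_1,\zeta_2\ne0$ and that \eqref{claim} fails. Then $z_1\ne z_2$, and Lemma \ref{lem:two} gives a map $Z=Z_{w,\psi}$ with $Z(\zeta_i)=z_i$. We have $|Z-z_1|\le3C_1s<R$, so the image of $Z$ is a compact subset of $\Di(z_0,2R)$. The distinct points $\zeta_1,\zeta_2$ both solve $\zeta_u(Z(\zeta))=\zeta$. This contradicts Lemma \ref{lem:one}.

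If $\zeta_1=\zeta_2=0$ there is nothing to prove. If, say, $\zeta_2=0\ne\zeta_1$, let $z_3$ be the first critical point of $u$ on the segment from $z_1$ to $z_2$. Apply the case just proved to $z_1$ and to points of $[z_1,z_3)$ tending to $z_3$. By continuity, $c_1s\,\Theta(\zeta_1,0)\le|z_1-z_3|\le|z_1-z_2|$. \hfill$\Box$

\section{The Limit $p\to\infty$}\label{sec:limit}

\subsection{The gradient bound.}

Since \eqref{twopoint} is homogeneous in $u$, it implies a Lipschitz estimate that is uniform in $p$.

\begin{Lem}\label{lem:lip}
If $2\le p<\infty$ and $u$ is $p$-harmonic in $\Di(z_0,4R)\subset\UU$, then
\[
H(du)\le\frac CR\osc_{\Di(z_0,4R)}u\qquad\text{in }\Di(z_0,2R).
\]
\end{Lem}

\begin{proof}
Let $z'$ maximize $(3R-|z-z_0|)\,|du(z)|$ over $\overline\Di(z_0,3R)$, where $|du|$ is the Euclidean norm. We may assume that the maximum is positive. Put $r=(3R-|z'-z_0|)/4$. Then $|du|\le2|du(z')|$ on $\Di(z',2r)$. By Theorem \ref{thm:twopoint}, \eqref{gauge} and \eqref{bilip},
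\[
|du(z)-du(z')|\le C|du(z')|\,\big(|z-z'|/r\big)^{1/\kappa},\qquad z\in\Di(z',r).
\]
So $|du-du(z')|\le|du(z')|/2$ on $\Di(z',cr)$. Integration along a radius gives $\osc u\ge cr|du(z')|/2$. Thus the maximum, which equals $4r|du(z')|$, is at most $C\osc u$.
\end{proof}

\subsection{Approximation.}

The next two lemmas are well known for the flat metric. We include proofs because our metrics are variable and need not be symmetric. The first follows \cite{BDM}, and the second is the argument of Armstrong and Smart \cite{AS} for Jensen's uniqueness theorem \cite{Je}.

\begin{Lem}\label{lem:limit}
If $p$-harmonic functions $u_p$ converge locally uniformly to $u$ in an open subset of $\UU$, along a sequence $p\to\infty$, then they converge in $C^1_{loc}$ and $u$ is $\infty$-harmonic.
\end{Lem}

\begin{proof}
The $C^1_{loc}$-convergence follows from Lemma \ref{lem:lip} and Theorem \ref{thm:twopoint}. Let $G$ and $v$ be as in Definition \ref{def:harmonic}, with $H(dv)\le L$ a.e., and let $\sigma>0$. For large $p$ the set $G_p=G\cap\{u_p>v+\sigma\}$ is relatively compact in $G$ and contains $G\cap\{u>v+2\sigma\}$. By minimality,
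\[
\int_{G_p}H(du_p)^p\,dm\le L^p\int_Gdm .
\]
Taking $p$-th roots and passing to the limit gives $H(du)\le L$ on $G\cap\{u>v+2\sigma\}$. Hence this bound holds on $\{u>v\}$, and in the same way on $\{u<v\}$. On $\{u=v\}$ we have $du=dv$ almost everywhere.
\end{proof}

\begin{Lem}\label{lem:unique}
Let $u,v$ be $\infty$-harmonic in a disc $G$ and continuous on $\overline G$. If $u=v$ on $\partial G$, then $u=v$ in $G$.
\end{Lem}

\begin{proof}
Let $d_F(z,z')$ be the least $F$-length of a path from $z$ to $z'$ in $\C$. Fix $C_0$ with $|z-z'|<C_0\,d_F(z,z')$ for $z\ne z'$, and let $G_n=\{z\in G:\operatorname{dist}(z,\partial G)\ge nC_0r\}$ for small $r>0$. For a function $h$ put
\[
h^r(z)=\max_{d_F(z,z')\le r}h(z'),\qquad h_r(z)=\min_{d_F(z',z)\le r}h(z').
\]

Let $z\in G_2$ and $b=(u^{2r}(z)-u(z))/(2r)$. We claim that on $\{d_F(z,\cdot)\le2r\}$ the function $u$ lies below the cone $\mathcal C=u(z)+b\,d_F(z,\cdot)$. Otherwise $O=\{d_F(z,\cdot)<2r,\ u>\mathcal C\}$ is nonempty. On $\partial O$ we have $u=\mathcal C$, and $H(d\mathcal C)\le b$ a.e., so $H(du)\le b$ a.e.\ in $O$. Follow a shortest path from $z\notin O$ to a point $z'\in O$, and let $z''$ be its last point outside $O$. Then $u(z')\le u(z'')+b\,d_F(z'',z')=\mathcal C(z')$, a contradiction.

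The claim gives $2u^r\le u+u^{2r}$ on $G_2$. Applied to $-v$ and the reversed metric, it gives $2v_r\ge v+v_{2r}$. Consider the continuous functions $\varphi=u^r$ and $\chi=v_r$ on $G_1$. On $G_2$ we have $\varphi^r=u^{2r}$, $\varphi_r\ge u$, $\chi_r=v_{2r}$ and $\chi^r\le v$. Therefore
\[
\varphi-\varphi_r\le\varphi^r-\varphi,\qquad\chi^r-\chi\le\chi-\chi_r\qquad\text{on }G_2 .
\]

Let $E$ be the set where $\varphi-\chi$ attains its maximum over $G_1$, and suppose that $E\subset G_2$. Let $E'$ be the subset of $E$ where $\varphi$ is largest. At $z\in E'$, maximality of $\varphi-\chi$ and the last display give
\[
\varphi^r-\varphi\le\chi^r-\chi\le\chi-\chi_r\le\varphi-\varphi_r\le\varphi^r-\varphi ,
\]
so all these terms are equal. A point realizing $\varphi^r(z)$ therefore lies in $E$. By the choice of $E'$, all the terms vanish, and $\varphi,\chi$ are constant near $z$. So $E'$ is nonempty, compact and open in $\C$, which is impossible.

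Thus $E$ meets $G_1\setminus G_2$. Letting $r\to0$ gives $u\le v$, and the reverse inequality follows by symmetry.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:riem} and \ref{thm:finsler}.}

Let $z_*\in\overline{\Omega'}$, and choose $R$ so that $G=\Di(z_*,4R)\Subset\UU\cap\Omega$. For $p<\infty$, Lemma \ref{lem:lip} and Theorem \ref{thm:twopoint} give, with $L=CR^{-1}\osc_Gu$,
\begin{equation}\label{final}
|\zeta_u(z_1)|\le L,\qquad\Theta\big(\zeta_u(z_1),\zeta_u(z_2)\big)\le CL^\kappa\frac{|z_1-z_2|}R,\qquad z_1,z_2\in\Di(z_*,R).
\end{equation}

Now let $u$ be $\infty$-harmonic, and let $u_p$ be the $p$-harmonic function in $G$ with the boundary values of $u$. Minimality and H\"older's inequality bound $u_p$ in $W^{1,4}(G)$ for $p\ge4$. Hence a subsequence converges uniformly on $\overline G$. By Lemma \ref{lem:limit} the convergence holds in $C^1_{loc}(G)$ and the limit is $\infty$-harmonic. By Lemma \ref{lem:unique} the limit is $u$. Thus $u\in C^1(G)$, and \eqref{final} holds also for $p=\infty$.

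In view of \eqref{gauge} and \eqref{bilip}, the estimate \eqref{final} gives claims a), b) and c) of Theorem \ref{thm:finsler} in $\Di(z_*,R)$. Finitely many such discs cover $\overline{\Omega'}$, which proves the theorem. For a Riemannian metric $\lambda_4=4$, and the choice $\kappa=3$ gives Theorem \ref{thm:riem}. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:sharp}.}

Apply Section \ref{sec:saddles} with $\eps_*=0$, $w=z_*$, $\psi=\delta\psi_4$ and any admissible $\kappa$. This gives maps $Z_\eps$ and $p$-harmonic functions $U_\eps$, which we normalize by $U_\eps(z_*)=0$. Here $\rho(t)=\delta e^{k_4t}$, and $k_4\to\lambda_4(z_*)-1$ as $\eps\to0$.

By \eqref{close}, along a sequence $\eps\to0$ the maps $Z_\eps$ converge to a map $Z$, uniformly on the unit disc and locally in $C^3$ away from the origin. By Proposition \ref{prop:geometry}, $Z$ is injective on $|\zeta|\le r_0$, and the inverses $Z_\eps^{-1}$ are defined and equicontinuous on a fixed disc about $z_*$. On this disc $U_\eps$ converges in $C^1$ to a function $U$ with $\zeta_U=Z^{-1}$. It is $\infty$-harmonic near $z_*$ by Lemma \ref{lem:limit}. Proposition \ref{prop:geometry} a) gives
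\[
|Z(\zeta)-z_*|\simeq|\zeta|^{\lambda_4(z_*)-1},
\]
which is claim a).

For b), note that $S(t,\cdot)/\rho(t)$ is within $C\delta$ of $k_4\psi_4$, which changes sign. If $\delta$ is small, each circle $|\zeta|=e^t\le r_0$ therefore contains a point $q=(t,\theta)$ with $S(q)=0$. The estimates \eqref{jacobian} and $|Z_t|\simeq\rho$ hold for the limit, with $\eps=0$, and so does \eqref{vertical}. On the curve through $q$ along which $y_1$ is constant, we have $|S(q')|\le C|\theta'-\theta|$. Integrating \eqref{vertical} along it, we obtain
\[
|Z(q')-Z(q)|\le C|\theta'-\theta|^3,\qquad\text{while}\qquad|\zeta'-\zeta|\ge c\,e^t|\theta'-\theta| .
\]
So at the non-critical point $Z(q)$ the map $\zeta_U$ satisfies no H\"older condition of exponent larger than $1/3$. By the reverse form of \eqref{bilip}, neither does $dU$. Finally, $Z(q)\to z_*$ as $t\to-\infty$. \hfill$\Box$

\section{A Conjecture on Rough Metrics}\label{sec:conj}

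The construction of the saddles uses several derivatives of the metric, and we expect that far less is needed. A perturbation of the metric enters the problem through $|du|^2$, for which Theorem \ref{thm:riem} gives the H\"older exponent $2/3$. Perturbations of higher regularity should therefore be negligible at small scales. We have no proof of this, and state it as a conjecture.

\begin{Con}
If a Riemannian metric on a surface is of class $C^\beta$ with $\beta>2/3$, then its $\infty$-harmonic functions are locally $C^{1,1/3}$.
\end{Con}

\end{document}
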